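\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\brak}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[The Butterfly Effect at Gibbs Equilibrium]{The Butterfly Effect for Weakly Perturbed\\ 2D Euler Dynamics at Gibbs Equilibrium}
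\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the 2-dimensional Euler equations on the torus with white noise vorticity, perturbed by a linear, enstrophy-preserving noise of logarithmic order and arbitrarily small intensity. Pathwise uniqueness holds for the noise alone. We prove that the Euler nonlinearity destroys it instantly: two solutions with the same initial datum and the same noise, obtained in the limit of vanishing thermal fluctuations, have finite mutual information at every positive time. This is the finite-time loss of predictability predicted by Lorenz. The unperturbed problem remains open.
\end{abstract}

\maketitle

\section{Introduction}

The 2-dimensional Euler equations in vorticity form,
\begin{equation}\label{eq:euler}\tag{2dE}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp\Delta^{-1}\omega,
\end{equation}
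formally preserve the Gaussian \emph{Energy-Enstrophy measures}
\[
d\mu_\beta(\omega)=\frac1{Z_\beta}\exp\Big(-\frac\beta2\int|u|^2dx-\frac12\int\omega^2dx\Big)d\omega,\qquad\beta\ge0,
\]
all of which are equivalent to white noise $\mu=\mu_0$. Albeverio and Cruzeiro \cite{AC} constructed solutions preserving these measures. Flandoli \cite{Fla}, and then Grotto, Luongo and Romito \cite{GLR} at finite temperature, obtained such solutions as equilibrium fluctuations of point vortices. All these constructions use compactness. Whether the initial datum determines the solution is an old open problem \cite{AF08}, and it is the main question left in \cite{GLR}.

There is a classical reason to expect a negative answer. Under $\mu$, eddies of wavenumber $K$ turn over in a time of order $1/K$. Lorenz \cite{Lor}, followed by Leith and Kraichnan \cite{LK}, argued that one turnover is enough for an error at wavenumber $2K$ to contaminate wavenumber $K$. These times are summable over dyadic scales, so an error at infinitely small scale should reach every finite scale in finite time. The effect is known as the \emph{real butterfly effect} \cite{PDS}, or as Eulerian \emph{spontaneous stochasticity}, and thermal noise has been proposed as its trigger \cite{BMEG}. The argument rests on a closure assumption: it takes for granted that the reversible dynamics never undoes the errors it has created.

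The aim of this paper is to prove Lorenz's prediction without any closure, for \eqref{eq:euler} perturbed by a very weak conservative noise. The noise rotates pairs of Fourier modes by independent Brownian angles. It mixes a mode of wavenumber $K$ with the other modes of its dyadic shell at rate $\nu(\log K)^{20}$, and with other shells at rate $\nu(\log\log K)^2$, where $\nu>0$ is arbitrary. The dynamics at wavenumber $K$ thus goes through $K^{1-o(1)}$ Euler turnovers before the noise is felt. Our results, stated in Section \ref{sec:background}, are the following.
\begin{enumerate}
\item In Theorem \ref{thm:entropy} we take two Galerkin approximations with the same conservative noise, each subject to its own vanishing viscosity and thermal fluctuations. Their mutual information at time $t$ is at most $\exp(C+C/t)$, \emph{uniformly in the cutoff}, even if they start from the same datum.
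\item In Theorem \ref{thm:limit} we remove cutoff and viscosity. We obtain two white noise solutions with the same datum and the same noise, whose joint law at each positive time is absolutely continuous with respect to that of two \emph{independent} white noises. Pathwise uniqueness therefore fails for almost every initial datum.
\end{enumerate}
The nonlinearity is responsible for this: if it is removed, pathwise uniqueness holds (Proposition \ref{prop:linear}). We do \emph{not} prove non-uniqueness for \eqref{eq:euler} itself, since our constants degenerate as $\nu\to0$. We do show that uniqueness, should it hold, is destroyed by an arbitrarily small linear perturbation of logarithmic order.

\bigskip

With Laplacian viscosity and thermal noise of fixed strength, the white noise dynamics is well posed \cite{DD,AF04}. Euler dynamics with transport noise and white noise marginals was studied in \cite{FL}. Rough transport noise causes a loss of uniqueness already in linear equations \cite{LR}, and there is a large literature on the resulting splitting of particle trajectories in prescribed velocity fields; see \cite{FM} for a recent result. Eulerian spontaneous stochasticity has been proved in solvable multiscale models \cite{MR}. For the Euler equations with unbounded vorticity, non-uniqueness is known for special data, with a force \cite{Vis} and recently without \cite{Cho,Coi,HQSZ}, whereas generic data with square-integrable vorticity are well posed \cite{Gal}. The closest results for typical data are those of \cite{BBP,BP}, where a Fisher information identity yields positive Lyapunov exponents for weakly damped stochastic systems, including Galerkin truncations of Navier-Stokes. They concern infinitesimal errors in a fixed finite dimension. We need to follow finite errors through infinitely many scales.

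The noise is a Brownian version of Kac's walk \cite{Kac}, and using a weak conservative noise as a source of ergodicity is an idea of Olla, Varadhan and Yau \cite{OVY}. The mutual information of the two solutions can only decrease. While it decreases slowly, each dyadic shell is close to being uniformly rotated, much as in the entropy method of \cite{GPV}. For uniformly rotated shells the closure can be computed exactly, and it shows that correlations cannot persist in a shell once a higher shell has lost them. We extract this from the evolution of a cubic observable, in the spirit of hypocoercivity \cite{Vil}. A logarithmic Sobolev inequality then turns small correlations into small mutual information, and an iteration as in Nash's work \cite{Nash} brings the latter down from infinity in finite time.

\section{Background Material and Main Results}\label{sec:background}

\subsection{Notation}
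We work with zero-average functions on $\T^2=\R^2/(2\pi\mathbb Z)^2$, with normalized Lebesgue measure. We write $|\cdot|$ for $L^2$, Euclidean and Hilbert-Schmidt norms, and $H^{-1-}=\bigcap_{\delta>0}H^{-1-\delta}$. Let $(e_a)$ be the orthonormal basis of functions $\sqrt2\cos(k_a\cdot x)$, $\sqrt2\sin(k_a\cdot x)$. For $j\ge1$ the \emph{shell} $V_j$ is spanned by the $e_a$ with $2^{j-1}\le|k_a|<2^j$; in this case we write $a\in V_j$ and $j(a)=j$. Its dimension satisfies $n_j\sim\frac{3\pi}44^j$, and $\Pi_j$, $\Pi_{\le j}$ are the orthogonal projections.

The letters $a,b,d$ label modes and $i,j,p$ label shells: $\omega_a=\brak{\omega,e_a}$ and $\omega_j=\Pi_j\omega$. Constants $C$ depend only on the parameter $\nu$ introduced below, and so does the large integer $l_0$.

\subsection{Gaussian Analysis and the Euler Nonlinearity}
Under $\mu$ the coordinates $\omega_a$ are independent standard Gaussians; $\mu_N$ denotes the law of $\Pi_{\le N}\omega$. A Hilbert-valued polynomial $P$ of degree $m\le3$ in Gaussian variables satisfies, by hypercontractivity \cite{Jan},
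\begin{equation}\label{eq:tails}
\PP\big(|P|>\lambda(\EE|P|^2)^{1/2}\big)\le C\exp(-\lambda^{2/m}/C).
\end{equation}
With $u_\phi=\nabla^\perp\Delta^{-1}\phi$, set
\[
B(\phi,\psi)=-\tfrac12\operatorname{div}(u_\phi\psi+u_\psi\phi),\quad B(\phi)=B(\phi,\phi),\quad B_{ab}^d=\brak{B(e_a,e_b),e_d}.
\]
Enstrophy is conserved and each $e_a$ is a steady state, so
\begin{equation}\label{eq:cyclic}
B_{ab}^d+B_{bd}^a+B_{da}^b=0,\qquad B_{aa}^d=0.
\end{equation}
In particular $B_{ab}^d$ vanishes unless its indices are distinct. Under $\mu$, the $k$-th complex Fourier coefficient of $B(\omega)$ has variance
\begin{equation}\label{eq:variance}
\frac12\sum_{q\ne0,k}(q\times k)^2\big(|q|^{-2}-|k-q|^{-2}\big)^2\le C|k|^2\log(2+|k|).
\end{equation}
Hence $B^a(\omega)=\lim_N\brak{B(\Pi_{\le N}\omega),e_a}$ exists in $L^2(\mu)$. This is the double stochastic integral in the weak vorticity formulation of \cite{Fla,GLR}.

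\subsection{The Conservative Noise}
Fix $\nu\in(0,1]$ and rates $r_j,\rho_j$ with
\begin{equation}\label{eq:rates}
\nu j^{20}\le r_j\le\nu^{-1}2^j,\qquad \rho_j=\nu\log^2j.
\end{equation}
The weakest choice $r_j=\nu j^{20}$ is the most interesting one; we allow the upper bound to be exceeded by a fixed constant factor so that it is always admissible. Define the symmetric array
\[
\sigma_{jj}=\frac{r_j}{n_j},\qquad\sigma_{ij}=\sigma_{ji}=\frac{\rho_j4^{i-j}}{n_j}\quad(i<j).
\]
For modes $a\neq b$ put $\sigma_{ab}=\sigma_{j(a)j(b)}$, and let $\alpha_a=\sum_{b\ne a}\sigma_{ab}\le C|k_a|$. Let $W_{ab}=-W_{ba}$ be standard Brownian motions, independent for distinct unordered pairs. We study
\begin{equation}\label{eq:model}
d\omega_a=B^a(\omega)\,dt+\sum_{b\ne a}\sqrt{2\sigma_{ab}}\,\omega_b\circ dW_{ab}.
\end{equation}

\begin{definition}\label{def:solution}
A white noise solution of \eqref{eq:model} is a process $\omega$ with paths in $C([0,\infty);H^{-1-})$, adapted to a filtration for which $W$ is Brownian, such that $\omega(t)$ has law $\mu$ for every $t$ and, for every $a$,
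\begin{equation}\label{eq:ito}
\omega_a(t)=\omega_a(0)+\int_0^t\big(B^a(\omega)-\alpha_a\omega_a\big)ds+\sum_{b\ne a}\sqrt{2\sigma_{ab}}\int_0^t\omega_b\,dW_{ab}.
\end{equation}
\end{definition}

For $\sigma=0$ this is the periodic version of the Energy-Enstrophy solutions of \cite{GLR} at $\beta=0$. The noise by itself cannot separate two solutions.

\begin{proposition}\label{prop:linear}
Remove $B^a$ from \eqref{eq:ito}. Then two white noise solutions on the same filtered space, with the same $W$ and the same initial datum, coincide.
\end{proposition}

\begin{proof}
The functions $v_a=\EE(\omega_a-\omega'_a)^2$ are bounded by $4$, vanish at $t=0$, and satisfy $\dot v_a=2\sum_b\sigma_{ab}(v_b-v_a)$ by It\^o's formula. Moreover $\sum_b\sigma_{ab}(j(b)-j(a))\le C_0\,j(a)$ for a constant $C_0>0$. For $\epsilon>0$, the functions $v_a-\epsilon e^{3C_0t}j(a)$ are negative at $t=0$, and all but finitely many stay negative forever. At the first time one of them vanished its derivative would be negative, which is impossible. Let $\epsilon\to0$.
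\end{proof}

\subsection{Functional Inequalities}
For a probability measure $\varpi$ write $\Ent_\varpi(g^2)=\int g^2\log(g^2/\int g^2d\varpi)\,d\varpi$. This functional is convex and $1$-homogeneous in $g^2$, hence subadditive. It also tensorizes: for a product measure it is at most the sum, over the factors, of the expected entropy in that factor with the others frozen. We use two more standard facts \cite{BGL,Mec,OV}.

First, let $\varpi$ be a standard Gaussian measure and $\varkappa=1$. Alternatively, let $\varpi$ be Haar measure on a product of groups $SO(n)$ with $n\ge n_0\ge3$, let $\varkappa=(n_0-2)/2$, and use the bi-invariant metric in which the generators of the coordinate plane rotations are orthonormal. In both cases the logarithmic Sobolev and Talagrand inequalities hold:
\begin{equation}\label{eq:lsi}
\Ent_\varpi(g^2)\le\frac2\varkappa\int|\nabla g|^2d\varpi,\qquad
\mathcal W_2^2(g^2\varpi,\varpi)\le\frac2\varkappa\Ent_\varpi(g^2),
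\end{equation}
the second one for $\int g^2d\varpi=1$, with $\mathcal W_2$ the Wasserstein distance.

Second, on $\R^n$ one has $\int\phi^2\log\phi^2\le\frac n2\log(\frac2{\pi en}\int|\nabla\phi|^2)$ whenever $\int\phi^2=1$. Take $\phi=g\sqrt\varpi$ for a probability density $\varpi$, and use $\log x\le\log\lambda+x/\lambda$. For all $\lambda>0$ this gives
\begin{equation}\label{eq:euclid}
\Ent_\varpi(g^2)\le\frac1\lambda\int|\nabla g|^2d\varpi+\int\Big(\frac n2\log\lambda-\log\varpi+\frac{|\nabla\log\varpi|^2}\lambda\Big)g^2d\varpi.
\end{equation}

\subsection{Main Results}
Let $\kappa=2^{-N}$. On $V_1\oplus\dots\oplus V_N$ consider the Galerkin approximation with viscosity $\kappa$ and thermal noise,
\begin{multline}\label{eq:galerkin}
d\omega_a=\brak{B(\omega),e_a}dt+\sum_{b\ne a,\ j(b)\le N}\sqrt{2\sigma_{ab}}\,\omega_b\circ dW_{ab}\\
-\kappa|k_a|^2\omega_a\,dt+\sqrt{2\kappa}\,|k_a|\,d\mathcal B_a,
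\end{multline}
where $\mathcal B_a$ are further independent Brownian motions. It is globally well posed, and it preserves $\mu_N$ by \eqref{eq:cyclic}. A \emph{Galerkin pair} $(\omega^N,\omega'^N)$ consists of two solutions with the same $W$ and independent thermal noises $\mathcal B,\mathcal B'$. The initial data are independent of the noises and both have law $\mu_N$; otherwise they are coupled arbitrarily. We denote by $\cH_N(t)$ the relative entropy of the law of the pair at time $t$ with respect to $\mu_N\otimes\mu_N$. This is the mutual information of the two solutions.

\begin{theorem}\label{thm:entropy}
For every $N$, every Galerkin pair and every $t>0$,
\[
\cH_N(t)\le\exp(C+C/t).
\]
\end{theorem}

\begin{theorem}\label{thm:limit}
Take Galerkin pairs with $\omega^N(0)=\omega'^N(0)$. The laws of $(\omega^N,\omega'^N,W)$ are tight. For every limit point $(\omega,\omega',W)$:
\begin{enumerate}
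\item $\omega$ and $\omega'$ are white noise solutions of \eqref{eq:model} on the same filtered space, with the same $W$ and $\omega(0)=\omega'(0)$.
\item For every $t>0$ the law of $(\omega(t),\omega'(t))$ has relative entropy at most $\exp(C+C/t)$ with respect to $\mu\otimes\mu$. In particular $\omega(t)\ne\omega'(t)$ almost surely, and $\omega$ is not a function of $(\omega(0),W)$.
\item The correlations $\varrho_a(t)=\EE[\omega_a(t)\omega'_a(t)]$ satisfy, for $t>0$ and $T\ge1$,
\[
\sum_a\varrho_a(t)^2\le3\exp(C+C/t),\qquad\frac1T\int_1^{T+1}|\varrho_a(t)|\,dt\le C_aT^{-1/4}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
By (3), at any positive time all but finitely many modes have correlation below any given threshold. Conditioning on $\omega(0)$ in (2) shows that the two solutions separate for $\mu$-almost every datum, hence for $\mu_\beta$-almost every datum. The exponent $20$ in \eqref{eq:rates} has not been optimized.
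\end{remark}

\section{Entropy Bounds}

This Section proves Theorem \ref{thm:entropy}. We fix $N$ and drop it from the notation. Write $X=(\omega,\omega')$, and regard $X_j=(\omega_j,\omega'_j)$ as an $n_j\times2$ matrix. The pair is a diffusion with invariant measure $\gamma=\mu_N\otimes\mu_N$ and generator $\cA+\cS$. Here $\cA$ is the Euler vector field acting on both copies, which is antisymmetric in $L^2(\gamma)$. The operator $\cS$ is symmetric, with $\int\varphi\,\cS\varphi\,d\gamma=-\int\Gamma(\varphi)d\gamma$ and
\begin{gather*}
\Gamma(\varphi)=\sum_{a<b}\sigma_{ab}(R_{ab}\varphi)^2+\kappa\sum_a|k_a|^2\big((\partial_a\varphi)^2+(\partial'_a\varphi)^2\big),\\
R_{ab}=\omega_b\partial_a-\omega_a\partial_b+\omega'_b\partial'_a-\omega'_a\partial'_b.
\end{gather*}
By Cauchy-Schwarz, with $\nabla_i$ the gradient in $X_i$,
\begin{equation}\label{eq:theta}
\Gamma(\varphi)\le C\sum_i\Theta_i|\nabla_i\varphi|^2,\qquad\Theta_i=\kappa4^i+\sum_{i'}\sigma_{ii'}|X_{i'}|^2.
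\end{equation}
Whenever both copies have law $\mu_N$, one has $\|\Theta_i\|_{L^q}\le Cq2^i$ for $q\ge1$.

We call $f$ a \emph{regular coupling} if it is a smooth probability density with respect to $\gamma$, bounded above and away from zero, and both marginals of $f\gamma$ are $\mu_N$. For such $f$ put
\[
g=\sqrt f,\qquad\cH=\Ent_\gamma(f),\qquad\cI=\int\Gamma(g)\,d\gamma.
\]
Any initial coupling is a weak limit of couplings with densities bounded above and below: average it over products of cells of a fine finite partition, and mix in a small multiple of $\gamma$. The solution depends continuously on its datum and entropy is lower semicontinuous, so it suffices to treat such data. The diffusion is elliptic, so its density $f_t$ is then a regular coupling for $t>0$, and
\begin{equation}\label{eq:production}
\frac d{dt}\cH=-4\cI,\qquad\Big|\frac d{dt}\EE\varphi-\EE\cA\varphi\Big|\le2\,\cI^{1/2}\big(\EE\Gamma(\varphi)\big)^{1/2}.
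\end{equation}
Here $\varphi$ is a $C^1$ function which grows polynomially together with its gradient. The integrations by parts are justified by a cutoff in $|X|$, which is annihilated by $\cA$ and by every $R_{ab}$.

We measure the correlation of shell $j$ by
\[
s_j=\frac{\brak{\omega_j,\omega'_j}}{n_j},\qquad c_j=\frac{\brak{\omega_j,\omega'_j}}{|\omega_j||\omega'_j|}.
\]
For independent copies these are of order $2^{-j}$. To discard fluctuations of that size, set
\[
\delta_j=j^{20}2^{-j},\qquad w_j=\sgn(s_j)\frac{(|s_j|-\delta_j)_+^2}{|s_j|}.
\]
Denoting by $w'_j$ the derivative with respect to $s_j$, we have
\begin{equation}\label{eq:w}
|s_j|-2\delta_j\le|w_j|\le(|s_j|-\delta_j)_+,\qquad0\le w'_j\le\min\Big(1,2\sqrt{|w_j|/\delta_j}\Big).
\end{equation}

\subsection{Gaussian Replacement}
Fix $j\ge l_0$ with $p=j+3\le N$, and let $K=2^j$, $L=j^7$. The effect of shell $p$ on shell $j$ is described by
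\[
F=\Pi_jB(\omega_p),\qquad\Psi=\brak{\omega'_j,F},\qquad\Lambda=2\sum_{a,b\in V_p}\sum_{d\in V_j}(B_{ab}^d)^2.
\]
The number $\Lambda$ is the sum in \eqref{eq:variance}, restricted to $q$ and $k-q$ in shell $p$ and summed over $k$ in shell $j$. The summand is homogeneous of degree zero, so by Riemann sums $\Lambda/K^4$ has a positive limit. Thus $\Lambda\ge K^4/C$.

\begin{lemma}\label{lem:replacement}
Let $f$ be a regular coupling. On some probability space there are $X\sim f\gamma$, a pair $\tilde X=(\tilde\omega,\tilde\omega')$ with both marginals $\mu_N$, a random variable $D\ge0$ and an event $\cE$ such that
\begin{gather}\label{eq:D}
\EE D^2\le Cj^{-20}\cI,\qquad\PP(\cE^c)\le Ce^{-j^2/C},\\
\label{eq:closure}
\EE\big[\cA\Psi(\tilde X)\,\big|\,s_j,c_j,c_p\big]=\Lambda(c_p^2-c_j),
\end{gather}
where $s_i,c_i$ are evaluated at $X$. On $\cE$, with $\eta=(1+D)/K$,
\begin{gather}\label{eq:b1}
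|\cA\Psi(X)-\cA\Psi(\tilde X)|\le LK^4\eta,\quad|\Psi(X)|\le LK^3\eta,\quad|\cA s_j(X)|\le LK\eta,\\
\label{eq:b2}
\Gamma(\Psi)(X)\le L^2K^5,\quad\Gamma(s_j)(X)\le L^2/K,\quad|s_j-c_j|+|s_p-c_p|\le L/K.
\end{gather}
\end{lemma}

\begin{proof}
\emph{Step 1: the coupling.} The group $SO(n_j)\times SO(n_p)$ acts on $X$ by rotating shells $j$ and $p$, in the same way for both copies. Let $\bar f$ be the Haar average of $f$, and sample $X^0\sim\bar f\gamma$. Given $X^0$, let $(O,O')$ be an optimal coupling of the probability measure $f(OX^0)\bar f(X^0)^{-1}dO$ with Haar measure. Then $X=OX^0$ has law $f\gamma$. Put $\bar X=O'X^0$ and $D=K\dist(O,O')$. By \eqref{eq:lsi},
\[
\EE D^2\le\frac{CK^2}{n_j^2}\sum_{i=j,p}\ \sum_{a<b\in V_i}\int(R_{ab}g)^2d\gamma\le Cj^{-20}\cI.
\]

For $i=j,p$, the Gram-Schmidt frame $(v,v')$ of $\bar X_i$ is uniform and independent of $X^0$, and
\[
\bar X_i=\Big(|\omega_i|v,\ |\omega'_i|\big(c_iv+\sqrt{1-c_i^2}\,v'\big)\Big).
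\]
Take independent $h_1,h_2,h_3$, respectively chi-distributed with $n_i$ and $n_i-1$ degrees of freedom and standard normal. Then $z=h_1v$ and $z'=h_3v+h_2v'$ are independent standard Gaussian vectors. Define
\[
\tilde X_i=\big(z,\ c_iz+\sqrt{1-c_i^2}\,z'\big),\qquad i=j,p,
\]
with independent choices for the two shells, and let $\tilde X$ agree with $X$ in all other shells. Given $X^0$, shells $j$ and $p$ of $\tilde X$ are independent Gaussian pairs with correlations $c_j$ and $c_p$. In particular $\tilde\omega$ and $\tilde\omega'$ have law $\mu_N$.

\emph{Step 2: the closure.} Define $F^*\in V_p$ by $\brak{F^*,\phi}=2\brak{B(\omega_p,\phi),\omega'_j}$ for $\phi\in V_p$. Then
\begin{equation}\label{eq:APsi}
\cA\Psi=\brak{\Pi_jB(\omega'),F}+\brak{\Pi_pB(\omega),F^*}.
\end{equation}
Evaluate at $\tilde X$, condition on $X^0$, and expand $B$ over pairs of shells. In the first term, $F$ is centred and even in shell $p$, so only the pair $(p,p)$ contributes; it gives $c_p^2\Lambda$. In the second term, $F^*$ is odd in each of the shells $j$ and $p$, so only $2B(\tilde\omega_j,\tilde\omega_p)$ contributes. It gives
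\[
4c_j\sum_{a,b\in V_p}\sum_{d\in V_j}B_{ab}^dB_{da}^b=2c_j\sum B_{ab}^d\big(B_{da}^b+B_{bd}^a\big)=-c_j\Lambda,
\]
by symmetry in $a,b$ and \eqref{eq:cyclic}. Since $s_j,c_j,c_p$ are functions of $X^0$, this proves \eqref{eq:closure}.

\emph{Step 3: the event $\cE$.} Let $[\phi]=\|u_\phi\|_\infty+K^{-1}\|\phi\|_\infty+K^{-2}\|\nabla\phi\|_\infty$. For each of the four white noises $\xi=\omega,\omega',\tilde\omega,\tilde\omega'$ we require
\begin{gather*}
[\xi_j]+[\xi_p]+[\Pi_{\le p+1}\xi]\le j^2,\qquad\big||\xi_i|-\sqrt{n_i}\big|\le j\quad(i=j,p),\\
|\Pi_{\le p}B(\xi)|\le j^3K^2,\qquad|\brak{\xi_j,B(\xi)}|\le j^4K^2.
\end{gather*}
We also require $\Theta_j(X)+\Theta_p(X)\le j^2K$, and that $|h_2-\sqrt{n_i}|$ and $|h_3|$ be at most $j$ in both shells.

Each condition fails with probability at most $Ce^{-j^2/C}$. For the first, the Gaussian fields defining $[\cdot]$ have pointwise variance $O(j)$, and their suprema are controlled on a grid of $CK^2$ points. For the second line use \eqref{eq:tails}, together with $\EE|\Pi_{\le p}B(\xi)|^2\le CjK^4$ and $\EE\brak{\xi_j,B(\xi)}^2\le3\EE|\Pi_jB(\xi)|^2$. The remaining conditions follow from Gaussian concentration and the moments of $\Theta_i$.

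Finally, $\Psi(\tilde X)$ is centred Gaussian given $\tilde\omega_p$, with standard deviation $|F(\tilde X)|$. In shell $j$,
\[
\brak{\tilde\omega'_j,B(\tilde\omega)}=c_j\brak{\tilde\omega_j,B(\tilde\omega)}+\sqrt{1-c_j^2}\,\brak{z',B(\tilde\omega)},
\]
and $\brak{z',B(\tilde\omega)}$ is centred Gaussian given $\tilde\omega$, with standard deviation $|\Pi_jB(\tilde\omega)|$. The same holds with the two copies exchanged. We require these three conditionally Gaussian variables to be at most $j$ standard deviations in size. This defines $\cE$, and \eqref{eq:D} holds.

\emph{Step 4: bounds on $\cE$.} For $\psi\in V_j\oplus V_p$ we have $|u_\psi|\le C|\psi|/K$. Hence
\[
|\Pi_{\le p}B(\psi,\phi)|\le CK[\Pi_{\le p+1}\phi]\,|\psi|.
\]
From $\brak{F^*,\phi}=\int(\phi\,u_{\omega_p}+\omega_pu_\phi)\cdot\nabla\omega'_j$ we also get
\[
|F^*|\le CK\min\big([\omega_p]|\omega'_j|,\ [\omega'_j]|\omega_p|\big).
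\]
On $\cE$ it follows that $|F|,|F^*|\le Cj^2K^2$, at $X$ and at $\tilde X$. By bilinearity, each of $F$, $F^*$, $\Pi_{\le p}B(\omega)$, $\Pi_{\le p}B(\omega')$ changes by at most $Cj^2K|X-\tilde X|$ between $X$ and $\tilde X$. Moreover
\[
|X-\tilde X|\le|X-\bar X|+|\bar X-\tilde X|\le C(D+j)\le CjK\eta.
\]
With \eqref{eq:APsi} this gives $|\cA\Psi(X)-\cA\Psi(\tilde X)|\le Cj^6K^4\eta$. Recall that $n_j\cA s_j=\brak{\omega'_j,B(\omega)}+\brak{\omega_j,B(\omega')}$. Step 3 gives $|\Psi(\tilde X)|\le Cj^3K^2$ and $|\cA s_j(\tilde X)|\le Cj^4$. Therefore $|\Psi(X)|\le Cj^3K^3\eta$ and $|\cA s_j(X)|\le Cj^4K\eta$, which proves \eqref{eq:b1} for large $j$.

The bounds \eqref{eq:b2} follow from \eqref{eq:theta}, from $|\nabla\Psi|\le|F|+|F^*|$ and $|\nabla s_j|\le C/K$, and from the bounds on $|\omega_i|,|\omega'_i|$.
\end{proof}

\subsection{Correlation Bounds}
The next estimate is the inverse cascade of errors. It is the only place where we use more about $\cA$ than its preservation of $\gamma$ and of the marginals.

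\begin{proposition}\label{prop:cascade}
Let $l\ge l_0$, $t\ge0$ and $\tau\ge2^{-l/2}$, and put $\bar\cI=\tau^{-1}\int_t^{t+\tau}\cI$. Let $\zeta$ be a $C^1$ function supported in $(t,t+\tau)$ and equal to $1$ on its middle half, with $0\le\zeta\le1$ and $|\dot\zeta|\le8/\tau$. Then, for $l<j\le N$,
\[
y_j:=\frac{4^j}\tau\int\zeta^2\,\EE w_j^2\le Cj^{-6}(1+\bar\cI).
\]
\end{proposition}

\begin{proof}
\emph{The top shells.} Let $j>N-3$. The thermal part of $\Gamma$ gives $\int|\nabla_jg|^2d\gamma\le C2^{-j}\cI$. By convexity the same bound holds for the square root of the marginal density of $X_j$. By \eqref{eq:lsi} we can couple $X_j$ with a standard Gaussian matrix $G$ so that $\EE|X_j-G|^2\le C2^{-j}\cI$. Outside an event of probability $Ce^{-j^2/C}$ we have $|s_j|\le C2^{-j}(j+|X_j-G|)$, and so $|w_j|\le C2^{-j}|X_j-G|$. Thus $4^j\EE w_j^2\le C2^{-j}(1+\cI)$.

\emph{The recursion.} Let $p=j+3\le N$. Write $w=w_j$, $\delta=\delta_j$, and apply Lemma \ref{lem:replacement} at each time. All functions of $X$ and $\tilde X$ below have second moments at most $K^C$, because the marginals are Gaussian. The event $\cE^c$ therefore contributes $O(K^{-10})$ to their expectations, and we omit such terms. They are dominated by the right-hand side of \eqref{eq:recursion}.

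Use \eqref{eq:production} with $\varphi=w\Psi$, for which $\cA\varphi=w\,\cA\Psi+w'\Psi\,\cA s_j$. Multiply by $\zeta^2/\Lambda$, integrate in time, and apply \eqref{eq:closure} and \eqref{eq:b1}:
\begin{multline}\label{eq:balance}
\int\zeta^2\,\EE[w(c_j-c_p^2)]\le C\int\zeta^2\,\EE\big[L|w|\eta+L^2w'\eta^2\big]\\
+\frac C{K^4}\int\zeta^2\,\cI^{1/2}\big(\EE\Gamma(\varphi)\big)^{1/2}+\frac{CL}{K\tau}\int\zeta\,\EE[|w|\eta].
\end{multline}
Since $c_p^2\le|c_p|$ and $2\delta_p+L/K\le\delta/2$, the bounds \eqref{eq:w} and \eqref{eq:b2} give on $\cE$
\[
w(c_j-c_p^2)\ge|w|\big(|w|+\delta/2-|w_p|\big)\ge\tfrac12w^2+\tfrac12\delta|w|-\tfrac12w_p^2.
\]
We now absorb the right-hand side of \eqref{eq:balance}. By \eqref{eq:w} and Young's inequality, for large $j$,
\begin{align*}
CL|w|\eta&\le\tfrac18\delta|w|+\tfrac1{16}w^2+C'L^2D^2/K^2,\\
CL^2w'\eta^2&\le\tfrac18\delta|w|+C'L^4K^{-4}\delta^{-2}+C'L^2D^2/K^2.
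\end{align*}
Here $L^4K^{-4}\delta^{-2}=j^{-12}K^{-2}$, and $L^2\EE D^2\le Cj^{-6}\cI$ by \eqref{eq:D}. Next, $\Gamma(\varphi)\le2L^4K^5(w^2+w'\eta^2)$ on $\cE$, so
\[
CK^{-4}\cI^{1/2}\big(\EE\Gamma(\varphi)\big)^{1/2}\le\tfrac1{16}\EE[w^2+w'\eta^2]+C'L^4K^{-3}\cI,
\]
and $w'\eta^2$ is absorbed as above. Finally $(K\tau)^{-2}\le1/K$, so the last term of \eqref{eq:balance} is at most
\[
\tfrac1{16}\int\zeta^2\,\EE w^2+C'L^2K^{-3}\int_t^{t+\tau}(1+\cI).
\]
Collecting terms,
\begin{equation}\label{eq:recursion}
\frac14\int\zeta^2\,\EE w_j^2\le\frac12\int\zeta^2\,\EE w_p^2+Cj^{-6}K^{-2}\tau(1+\bar\cI).
\end{equation}
That is, $y_j\le\frac1{32}y_{j+3}+Cj^{-6}(1+\bar\cI)$. Downward induction from the top shells concludes the proof.
\end{proof}

\subsection{A Logarithmic Sobolev Inequality for Couplings}
Small correlations do not by themselves imply small mutual information. Information could hide in the fine structure of the Gram matrices $X_j^TX_j$, which rotations within a shell preserve. The slow rotations between different shells serve to exclude this.

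\begin{proposition}\label{prop:static}
For every $l\ge l_0$ and every regular coupling,
\[
\cH\le C\Big(l4^l+\frac{\cI}{l^2}+\sum_{l<j\le N}j4^j\,\EE w_j^2\Big).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: pointwise gradient bounds.} Call a shell $j>l$ \emph{good} at $X$ if
\[
\|X_j^TX_j/n_j-\mathrm{Id}\|_{\rm op}\le1/5,\qquad|X_{<j}|^2\le3n_j.
\]
Let $\varphi$ be smooth and $Y_j=\nabla_j\varphi$, an $n_j\times2$ matrix. Let $i\ge l$, and suppose that all shells $j>i$ are good at $X$. We claim that at this point
\begin{equation}\label{eq:hardy}
\sum_{j>m}|Y_j|^2\le\frac C{\rho_m}\Gamma(\varphi)\quad(m\ge i),\qquad|Y_{\le i}|^2\le C4^i\,\Gamma(\varphi).
\end{equation}
If $i\ge N$ the first bound is empty, and the second holds because $\kappa=2^{-N}$. Let $i<N$. For $i'<j$,
\[
\Gamma_{i'j}:=\sum_{a\in V_{i'},\,b\in V_j}(R_{ab}\varphi)^2=|Y_{i'}X_j^T-X_{i'}Y_j^T|^2.
\]
If shell $j$ is good, the triangle inequality gives
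\begin{equation}\label{eq:triangle}
(4n_j/5)^{1/2}|Y_{i'}|\le\Gamma_{i'j}^{1/2}+\|X_{i'}\|_{\rm op}|Y_j|.
\end{equation}
For two consecutive good shells we have $\|X_j\|_{\rm op}^2\le6n_j/5\le\frac12\cdot4n_{j+1}/5$, since $l_0$ is large. Therefore
\[
|Y_j|^2\le\tfrac34|Y_{j+1}|^2+C\sigma_{j,j+1}\Gamma_{j,j+1}/\rho_{j+1}.
\]
Sum over $m<j<N$, and use $|Y_N|^2\le4\cdot2^{-N}\Gamma(\varphi)$. This proves the first bound in \eqref{eq:hardy}. For the second, square \eqref{eq:triangle} with $j=i+1$ and sum over $i'\le i$. Then use $\sigma_{i',i+1}n_{i+1}\ge4^{-i}/C$, the bound $|X_{\le i}|^2\le3n_{i+1}$, and the first bound for $Y_{i+1}$.

\emph{Step 2: localization of the highest bad shell.} Let $\vartheta_j\in[0,\pi/2]$ be a fixed smooth function of $X_j^TX_j/n_j$ and $|X_{<j}|^2/n_j$. We take it equal to $\pi/2$ where shell $j$ is not good, and equal to $0$ where $\|X_j^TX_j/n_j-\mathrm{Id}\|_{\rm op}\le1/10$ and $|X_{<j}|^2\le2n_j$. Set
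\[
\chi_l=\prod_{l<j\le N}\cos\vartheta_j,\qquad\chi_i=\sin\vartheta_i\prod_{i<j\le N}\cos\vartheta_j\quad(l<i\le N).
\]
If $N\le l$, there is only $\chi_l=1$. These are spherical coordinates, so $\sum_i\chi_i^2=1$ and $\sum_i\Gamma(\chi_i)\le\sum_j\Gamma(\vartheta_j)$. Since $|\nabla\vartheta_j|^2\le C4^{-j}$, the bound \eqref{eq:theta} gives $\EE\Gamma(\vartheta_j)\le C2^{-j}$.

Put $g_i=\chi_ig$, $m_i=\int g_i^2d\gamma$ and $\cI_i=\int\Gamma(g_i)d\gamma$. Then
\begin{equation}\label{eq:ims}
\cH\le\sum_i\Ent_\gamma(g_i^2),\qquad\sum_i\cI_i\le\cI+C.
\end{equation}
The quantities $|\omega_i|$, $|\omega'_i|$, $|\omega_{<i}|$, $|\omega'_{<i}|$ have their Gaussian laws, and $\EE|X_{<i}|^2\le n_i$. Hence, for $i>l$,
\begin{equation}\label{eq:mass}
m_i\le\PP(|s_i|>1/20)+Ce^{-n_i/C}\le C\EE w_i^2+Ce^{-n_i/C}.
\end{equation}

\emph{Step 3: the entropy of each piece.} All shells above $i$ are good on the support of $g_i$, so \eqref{eq:hardy} holds everywhere for $\varphi=g_i$. Let $M=\lceil2^{l/30}\rceil$, so that $\rho_M\ge l^2/C$. We tensorize $\Ent_\gamma(g_i^2)$ over the following factors.

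\emph{(a) All shells $j>\max(i,M)$ together.} By \eqref{eq:lsi} and \eqref{eq:hardy}, they contribute at most $C\cI_i/l^2$.

\emph{(b) All shells $j\le i$ together.} Apply \eqref{eq:euclid} to the Gaussian density in dimension at most $C4^i$, with $\lambda=4^il^2$. By \eqref{eq:hardy} the contribution is at most
\[
C\cI_i/l^2+Ci4^im_i+2\int|X_{\le i}|^2g_i^2d\gamma\le C\cI_i/l^2+Ci4^im_i+C2^{-i}.
\]
The last step uses the Gaussian tails of $|\omega_{\le i}|$ and $|\omega'_{\le i}|$ under $f\gamma$.

\emph{(c) Each shell $i<j\le\min(M,N)$ separately.} Freeze the other shells and write $n=n_j$. Let $\bar g_i^2$ be the average of $g_i^2$ over $SO(n)$, a function of $S=X_j^TX_j$. The entropy of $g_i^2$ in $X_j$ is the mean entropy along the orbits plus the entropy of $\bar g_i^2$. By \eqref{eq:lsi}, the first part contributes at most
\[
\frac C{r_j}\sum_{a<b\in V_j}\sigma_{ab}\int(R_{ab}g_i)^2d\gamma,
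\]
and the sum of these terms over $j$ is at most $C\cI_i/l^2$.

For the second part, let $Z_j=(S-n\,\mathrm{Id})/\sqrt n$, a point of a $3$-dimensional space. Under $\gamma$ it has the Wishart density $\varpi\propto(\det S)^{(n-3)/2}e^{-\operatorname{tr}S/2}$. This density is maximal at $S=(n-3)\mathrm{Id}$, and its maximum is at least $1/C$ because $\int|Z_j|^2d\gamma\le C$. The convex set $n/2\le S\le2n$ contains the maximum point and the support of $\bar g_i$. On this set, differentiation gives
\[
|\nabla\log\varpi|\le C(1+|Z_j|),\qquad\text{hence}\qquad-\log\varpi\le C(1+|Z_j|^2).
\]
On the same set $Z_j\mapsto S^{1/2}$ is $C$-Lipschitz. Writing $X_j=US^{1/2}$, with $U$ a uniform orthonormal frame, we see that $|\nabla_{Z_j}\bar g_i|^2$ is at most $C$ times the orbit average of $|\nabla_jg_i|^2$. Now \eqref{eq:euclid} with $\lambda=l^2$ bounds the second part by
\[
\frac C{l^2}\int|\nabla_jg_i|^2d\gamma+C\int(\log l+|Z_j|^2)g_i^2d\gamma.
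\]
By \eqref{eq:hardy}, the gradient terms add up to at most $C\cI_i/l^2$.

\emph{Step 4: summation.} Summing over $i$ and using \eqref{eq:ims},
\[
\cH\le C\Big(\frac{\cI}{l^2}+l4^l+\sum_{l<i\le N}i4^im_i+\sum_{l<j\le\min(M,N)}\big(\log l+\EE|Z_j|^2\big)\Big).
\]
The diagonal entries of $Z_j$ have bounded second moments, since the marginals are Gaussian. For the off-diagonal entry, \eqref{eq:w} gives $n_j\EE s_j^2\le Cj^{40}+C4^j\EE w_j^2$. Since $M^{41}\le C4^l$, the claim follows from \eqref{eq:mass}.
\end{proof}

\subsection{Coming Down from Infinity}

\begin{proof}[Proof of Theorem \ref{thm:entropy}]
Let $l\ge l_0$ and $\tau\ge2^{-l/2}$. By \eqref{eq:production}, $\cH$ is non-increasing and $\bar\cI\le\cH(t)/(4\tau)$. Average Proposition \ref{prop:static} in time against $\zeta^2$, and apply Proposition \ref{prop:cascade}. Since $\sum_{j>l}j^{-5}\le l^{-2}$, there is a constant $C_1$ such that
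\[
\cH(t+\tau)\le C_1\Big(l4^l+\frac{\cH(t)}{l^2\tau}\Big).
\]
Take $\tau=\tau_l=16C_1/l^2$. There is $l_1\ge l_0$, depending only on $\nu$, such that $\tau_l\ge2^{-l/2}$ and $C_1l4^l\le8^l/2$ for all $l\ge l_1$. For these $l$,
\[
\cH(t)\le8^{l+1}\quad\Longrightarrow\quad\cH(t+\tau_l)\le8^l.
\]
The initial entropy is finite by our reduction, so we can iterate from a sufficiently large index down to $l$. This gives $\cH(t)\le8^l$ whenever $t\ge32C_1/l$, because $\sum_{l'\ge l}\tau_{l'}\le32C_1/l$. Choose $l=\max(l_1,\lceil32C_1/t\rceil)$. The resulting bound depends neither on $N$ nor on $\cH(0)$.
\end{proof}

\section{A Limit Theorem for Pairs of Solutions}

In this Section we prove Theorem \ref{thm:limit}.

\subsection{Compactness}
Write \eqref{eq:galerkin} in It\^o form. Stationarity, \eqref{eq:variance} and the Burkholder inequality give, for $q\ge2$, $|t-s|\le1$ and $\delta\in(0,1)$,
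\[
\|\omega^N_a(t)-\omega^N_a(s)\|_{L^q}\le C_q\min\big(1,|k_a|^2|t-s|^{1/2}\big)\le C_q|k_a|^{\delta/2}|t-s|^{\delta/8}.
\]
Summing over modes, the increments have all moments of order $|t-s|^{\delta/8}$ in $H^{-1-\delta}$. Kolmogorov's criterion and the compactness of Sobolev embeddings show that $\omega^N$ and $\omega'^N$ are tight in $C([0,\infty);H^{-1-})$. The family $W$ has a fixed law in a countable product of path spaces, so the triples are tight.

\subsection{Passage to the Limit}
Let $(\omega,\omega',W)$ be a limit point. Both $\omega(t)$ and $\omega'(t)$ have law $\mu$, and $\omega(0)=\omega'(0)$. Independence of the increments of $W$ from the past passes to the limit, so $W$ is Brownian for the joint filtration.

Fix a mode $a$. The viscous and thermal terms tend to zero, and the truncated It\^o correction tends to $\alpha_a$. Replace the nonlinearity by $\brak{B(\Pi_{\le M}\omega^N),e_a}$, and restrict the noise to $j(b)\le M$. By \eqref{eq:variance} and $\sum_b\sigma_{ab}<\infty$, the error tends to zero in $L^2$ as $M\to\infty$, uniformly in $N$, and likewise for the limit process. For fixed $M$ the drift is a continuous functional of the path, and the finitely many stochastic integrals converge jointly in law \cite{KP}. Thus \eqref{eq:ito} holds for $\omega$ and $\omega'$, which proves (1).

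Relative entropy decreases under projections and is lower semicontinuous. So the bound of Theorem \ref{thm:entropy} holds for every finite-dimensional projection of $(\omega(t),\omega'(t))$, and hence for the pair itself. The diagonal is $\mu\otimes\mu$-null, so $\omega(t)\ne\omega'(t)$ almost surely. The pairs $(\omega,W)$ and $(\omega',W)$ have the same law. If $\omega$ were a function of $(\omega(0),W)$, then $\omega'$ would be the same function of the same variables, a contradiction. This proves (2).

For (3), apply the entropy inequality to $\frac12\sum_a\varrho_a\omega_a\omega'_a$, summed over finitely many modes. Since $|\varrho_a|\le1$, the relative entropy of the pair is at least
\[
\sum_a\Big(\frac{\varrho_a^2}2+\frac12\log\Big(1-\frac{\varrho_a^2}4\Big)\Big)\ge\frac13\sum_a\varrho_a^2.
\]
This gives the first bound, for the limit and for Galerkin pairs.

For the second bound, consider first a Galerkin pair whose law is a regular coupling. Since $R_{ab}(\omega_a\omega'_b)=\omega_b\omega'_b-\omega_a\omega'_a$, an integration by parts gives $|\varrho_a-\varrho_b|\le C\|R_{ab}g\|_{L^2(\gamma)}$. Average over $b\in V_j$, where $j(a)<j\le N$. For $t\ge1$ we obtain
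\[
|\varrho_a(t)|\le C2^{-j}+C_a2^j\,\cI(t)^{1/2}.
\]
By \eqref{eq:production} and Theorem \ref{thm:entropy}, $\int_1^\infty\cI\le C$. The average of $|\varrho_a|$ over $[1,T+1]$ is therefore at most $C2^{-j}+C_a2^jT^{-1/2}$. This bound passes to equal initial data and then to the limit $N\to\infty$, where it holds for every $j>j(a)$. Choosing $2^j$ of order $2^{j(a)}T^{1/4}$ completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{AC} S. Albeverio, A.-B. Cruzeiro, Global flows with invariant (Gibbs) measures for Euler and Navier-Stokes two dimensional fluids, \emph{Comm. Math. Phys.} 129 (1990).

\bibitem{AF04} S. Albeverio, B. Ferrario, Uniqueness of solutions of the stochastic Navier-Stokes equation with invariant measure given by the enstrophy, \emph{Ann. Probab.} 32 (2004).

\bibitem{AF08} S. Albeverio, B. Ferrario, Some methods of infinite dimensional analysis in hydrodynamics: an introduction, in \emph{Lecture Notes in Math.} 1942, Springer, 2008.

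\bibitem{BGL} D. Bakry, I. Gentil, M. Ledoux, \emph{Analysis and Geometry of Markov Diffusion Operators}, Springer, 2014.

\bibitem{BMEG} D. Bandak, A. Mailybaev, G. Eyink, N. Goldenfeld, Spontaneous stochasticity amplifies even thermal noise to the largest scales of turbulence in a few eddy turnover times, \emph{Phys. Rev. Lett.} 132 (2024).

\bibitem{BBP} J. Bedrossian, A. Blumenthal, S. Punshon-Smith, A regularity method for lower bounds on the Lyapunov exponent for stochastic differential equations, \emph{Invent. Math.} 227 (2022).

\bibitem{BP} J. Bedrossian, S. Punshon-Smith, Chaos in stochastic 2d Galerkin-Navier-Stokes, \emph{Comm. Math. Phys.} 405 (2024).

\bibitem{Cho} H. Choi, Nonuniqueness of solutions to 2D incompressible Euler equations with unbounded vorticity, arXiv:2610.37653.

\bibitem{Coi} M. P. Coiculescu, Non-uniqueness of weak solutions to the unforced two-dimensional Euler equations with vorticity in $L^1\cap L^p$, Parts I and II, arXiv:2610.30655, arXiv:2611.10211.

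\bibitem{DD} G. Da Prato, A. Debussche, Two-dimensional Navier-Stokes equations driven by a space-time white noise, \emph{J. Funct. Anal.} 196 (2002).

\bibitem{FM} C. Fefferman, S. Mayboroda, Richardson dispersion, anomalous dissipation, and an Obukhov-Corrsin-Yaglom law for a kinematic model of turbulence, arXiv:2611.07694.

\bibitem{Fla} F. Flandoli, Weak vorticity formulation of 2D Euler equations with white noise initial condition, \emph{Comm. Partial Differential Equations} 43 (2018).

\bibitem{FL} F. Flandoli, D. Luo, $\rho$-white noise solution to 2D stochastic Euler equations, \emph{Probab. Theory Related Fields} 175 (2019).

\bibitem{Gal} L. Galeati, The 2D Euler equations are well-posed for generic initial data in $L^2$, arXiv:2604.14100.

\bibitem{GLR} F. Grotto, E. Luongo, M. Romito, Gibbs equilibrium fluctuations of point vortex dynamics, \emph{Ann. Appl. Probab.} 34 (2024).

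\bibitem{GPV} M. Z. Guo, G. C. Papanicolaou, S. R. S. Varadhan, Nonlinear diffusion limit for a system with nearest neighbor interactions, \emph{Comm. Math. Phys.} 118 (1988).

\bibitem{HQSZ} T. Y. Hou, X. Qin, P. Song, W. Zhang, Nonuniqueness of the 2D Euler evolutions with $L^1\cap L^p$ vorticity, arXiv:2610.40553.

\bibitem{Jan} S. Janson, \emph{Gaussian Hilbert Spaces}, Cambridge University Press, 1997.

\bibitem{Kac} M. Kac, Foundations of kinetic theory, \emph{Proc. Third Berkeley Symposium}, vol. III, 1956.

\bibitem{KP} T. G. Kurtz, P. Protter, Weak limit theorems for stochastic integrals and stochastic differential equations, \emph{Ann. Probab.} 19 (1991).

\bibitem{LR} Y. Le Jan, O. Raimond, Integration of Brownian vector fields, \emph{Ann. Probab.} 30 (2002).

\bibitem{LK} C. E. Leith, R. H. Kraichnan, Predictability of turbulent flows, \emph{J. Atmos. Sci.} 29 (1972).

\bibitem{Lor} E. N. Lorenz, The predictability of a flow which possesses many scales of motion, \emph{Tellus} 21 (1969).

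\bibitem{MR} A. Mailybaev, A. Raibekas, Spontaneously stochastic Arnold's cat, \emph{Arnold Math. J.} 9 (2023).

\bibitem{Mec} E. Meckes, \emph{The Random Matrix Theory of the Classical Compact Groups}, Cambridge University Press, 2019.

\bibitem{Nash} J. Nash, Continuity of solutions of parabolic and elliptic equations, \emph{Amer. J. Math.} 80 (1958).

\bibitem{OVY} S. Olla, S. R. S. Varadhan, H.-T. Yau, Hydrodynamical limit for a Hamiltonian system with weak noise, \emph{Comm. Math. Phys.} 155 (1993).

\bibitem{OV} F. Otto, C. Villani, Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality, \emph{J. Funct. Anal.} 173 (2000).

\bibitem{PDS} T. N. Palmer, A. D\"oring, G. Seregin, The real butterfly effect, \emph{Nonlinearity} 27 (2014).

\bibitem{Vil} C. Villani, Hypocoercivity, \emph{Mem. Amer. Math. Soc.} 202 (2009).

\bibitem{Vis} M. Vishik, Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid, Parts I and II, arXiv:1805.09426, arXiv:1805.09440.

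\end{thebibliography}

\end{document}
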